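\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\fr}{\mathfrak}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diam}{diam}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{corol}[lemma]{Corollary}
\newtheorem{conj}[lemma]{Conjecture}
\numberwithin{equation}{section}

\begin{document}

\title{Cheng's inequality on compact Lie groups without curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every left-invariant Riemannian or sub-Riemannian metric on a compact connected Lie group of dimension $n$ satisfies $\lambda_1\diam^2\leq Cn^2$, where $C$ is an absolute constant. This establishes the eigenvalue conjecture of Eldredge, Gordina and Saloff-Coste with the optimal dependence on the dimension, and it extends the transference theorem for lattices from tori to all compact Lie groups. The proof rests on a lower bound for the volume of metric balls, which we obtain by alternating free and conditioned pieces of Brownian motion. We give applications to compact homogeneous spaces and to control systems.
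\end{abstract}

\maketitle

\section{Introduction}

\subsection{The diameter and the first eigenvalue}
Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n$, and let $\lambda_1$ be the smallest positive eigenvalue of its Laplacian. If the Ricci curvature is non-negative, Cheng's theorem (\cite{Ch75}) gives
\begin{equation}\label{cheng}
\lambda_1\diam^2\leq 2n(n+4).
\end{equation}
On a flat torus $\mathbb R^n/\Lambda$, the diameter is the covering radius of $\Lambda$, and $\sqrt{\lambda_1}/2\pi$ is the length of a shortest non-zero vector of the dual lattice. In this case \eqref{cheng} is, up to the value of the constant, Banaszczyk's transference theorem (\cite{Ba93}), and the order $n^2$ is optimal. We ask whether symmetry can replace the curvature hypothesis.

\subsection{Left-invariant metrics and uniform doubling}
Li proved that $\lambda_1\diam^2\geq \pi^2/4$ on every compact homogeneous manifold (\cite{Li80}, see also \cite{JL17}). The left-invariant metrics on a compact Lie group have in general no common lower Ricci bound, even after normalizing the diameter. Nevertheless, Eldredge, Gordina and Saloff-Coste proposed the following converse.

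\begin{conj}\label{EGS}\emph{(\cite{EGS18})} For every compact connected Lie group $G$, the product $\lambda_1\diam^2$ is bounded over all left-invariant metrics on $G$.
\end{conj}

They reduced it to a uniform bound for the volume doubling constants of these metrics, and proved such a bound for $SU(2)$. Uniform doubling was later obtained for quotients of $SU(2)\times\mathbb R^n$ (\cite{EGS25}) and for nilpotent groups (\cite{BZ26}, \cite{EGS26}). Souris obtained it for three-parameter families of metrics on homogeneous spaces with cyclic Lie brackets (\cite{So26}), and that work was our starting point. Lauret proved Conjecture \ref{EGS} within several families of metrics (\cite{La19}, \cite{La20a}). He also posed the same question for homogeneous spaces $G/K$, and answered it when $G$ is semisimple and the isotropy representation is multiplicity free (\cite{La20b}). In these results the constants depend on the space.

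\subsection{Main results}
We show that Cheng's inequality holds, up to an absolute factor, for all left-invariant metrics on all compact Lie groups.

\begin{theorem}\label{main} There exists an absolute constant $C$ such that, for every compact connected Lie group $G$ of dimension $n\geq1$ and every left-invariant Riemannian metric $g$ on $G$,
\[ \lambda_1(G,g)\diam(G,g)^2\leq Cn^2. \]
In every dimension, this is optimal up to the value of $C$.
\end{theorem}

The theorem follows from a volume growth estimate. Let $\mu$ be the Haar probability measure on $G$, and let $B_g(r)$ be the ball of radius $r$ about the identity.

\begin{theorem}\label{volume} There exists an absolute constant $C$ such that, for $G$ and $g$ as above and $0<\varepsilon\leq1$,
\[ \mu\Big(B_g\big(\varepsilon n/\sqrt{\lambda_1}\big)\Big)\geq \exp\big(-Cn\varepsilon^{-C}\big). \]
\end{theorem}

We neither use nor prove uniform doubling, and we do not try to make the constants small.

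\subsection{Applications}
The first application answers Lauret's question for all connected isotropy groups.

\begin{corol}\label{homog} Let $K$ be a closed connected proper subgroup of a compact connected Lie group $G$. Every $G$-invariant metric on $G/K$ satisfies $\lambda_1\diam^2\leq C(\dim G)^2$.
\end{corol}

This has the order of Cheng's bound whenever $\dim G$ is comparable to $\dim G/K$, for example on all full flag manifolds. Our argument does not replace $\dim G$ by $\dim G/K$ in general. The second application is the sub-Riemannian form of Theorem \ref{main}.

\begin{corol}\label{control} Let $Z_1,\dots,Z_m$ generate the Lie algebra of a compact connected Lie group $G$ of dimension $n$, and let $\lambda$ be the smallest positive eigenvalue of $-\sum Z_i^2$ on $L^2(G)$. Every element of $G$ can be reached from the identity by a solution of $\dot x=\sum u_i(t)Z_i(x)$ with $\int|u(t)|\,dt\leq Cn/\sqrt\lambda$.
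\end{corol}

For $G=SU(N)$, this means that any controllable driftless system on $N$ levels produces every element of $SU(N)$ exactly, at cost at most $CN^2/\sqrt\lambda$.

\subsection{Methodology and organization of the paper}
Normalize $\lambda_1=1$. Two sets of measure $e^{-Cn}$ lie within distance $O(n)$, so it suffices to find a ball of radius $O(n)$ and measure $e^{-Cn}$. We start from an arbitrarily small ball and enlarge it in stages. Up to logarithms of $\ell$, the stage of \emph{resolution} $\ell$ raises the measure from $e^{-2n\ell}$ to $e^{-n\ell}$. If it uses a Brownian path of duration $t$, conditioned on an event of probability $e^{-n\ell}$, it adds about $\sqrt{tn\ell}$ to the radius. We therefore need $t\leq n\ell^{-1-c}$. The natural estimates give only $t\approx n/\ell$, with extra powers of $\log n$.

In Section \ref{prelim} we introduce \emph{schemes}, which are paths made of free and conditioned Brownian pieces. In Section \ref{gram} we show that a scheme spreads mass over a large set as soon as the Gramian of its free pieces is well conditioned. Section \ref{increase} contains the main point. In a very short time the Gramian acquires $\ell^{1/5}$ directions at resolution $\ell$, and a single conditioned piece of duration about $1/\ell$ moves many of them into new positions at once. This gives the extra power of $\ell$. In Sections \ref{coarse} and \ref{fine} we build the schemes on the intervals $\ell\leq n^{1/20}$ and $\ell>n^{1/20}$. In Section \ref{proofs} we prove the theorems, and in Section \ref{apps} the corollaries.

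Several of the tools are borrowed. The use of complex time follows Coulhon and Sikora (\cite{CS08}). The choice of weights by minimizing a determinant is a variant of Forster's transform (\cite{Fo02}). Lemma \ref{last} adapts the small ball method for least singular values (\cite{KM15}, \cite{Ol16}), and two stopping time arguments follow Hoffmann-J\o rgensen (\cite{HJ74}). Malliavin calculus on groups of large dimension was used by Pillai and Smith for Kac's walk (\cite{PS26}).

\section{Preliminaries and notation}\label{prelim}

\subsection{The reference inner product}
We scale $g$ so that $\lambda_1=1$. The letters $C,c$ denote positive absolute constants that may change from line to line. The parameter $\ell$ always satisfies $\ell\geq\ell_0$, where $\ell_0$ is a sufficiently large absolute constant.

Let $X_1,\dots,X_n$ be a $g$-orthonormal basis of the Lie algebra $\fr g$, so that the Laplacian is $L=\sum X_\alpha^2$. The Haar average of the tensor $A=\sum X_\alpha\otimes X_\alpha$ is dual to an $\Ad$-invariant inner product $Q$. \emph{All norms, adjoints and traces refer to $Q$.} We write $\|\cdot\|$ and $\|\cdot\|_2$ for the operator and Hilbert--Schmidt norms. For an operator $B$ on $\fr g$, put $x\cdot B=\Ad_xB\Ad_x^{-1}$ and $\overline B=\int x\cdot B\,d\mu(x)$, and let $B|_E$ be the compression of $B$ to a subspace $E$. We call $B$ invariant if $B=\overline B$. By construction $\overline A=1$, so that $\tr(B(x\cdot A))=\tr B$ for invariant $B$.

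Let $\gamma_t$ be the Brownian motion with generator $L$ and $\gamma_0=e$. In a finite-dimensional orthogonal representation $\pi$, we have $\E\pi(\gamma_t)=e^{t\pi(L)}$. If $\overline v$ is the invariant part of a vector $v$, then
\begin{equation}\label{gap}
|e^{t\pi(L)}v-\overline v|\leq e^{-t}|v|,\qquad |e^{z\pi(L)}v|\leq|v|\quad(\operatorname{Re}z\geq0).
\end{equation}
The \emph{Gramian} of $\gamma$ is $\Gamma_t=\int_0^t\gamma_r\cdot A\,dr$. It satisfies $\overline{\Gamma_t}=t$ and $\Gamma_{s+t}=\Gamma_s+\gamma_s\cdot\Gamma_t'$, where $\Gamma'$ is a copy of $\Gamma$ independent of the path up to time $s$.

\subsection{Determinants and invariant weights}
For $B\geq0$, set $h(B)=\log\det(1+B)$. This function is increasing, and $h(B|_E)\leq h(B)$. The identity
\[ h(S+B)-h(S)=\log\det\big(1+(1+S)^{-1}B\big) \]
shows that the increments of $h$ decrease as $S$ increases. We refer to this as \emph{submodularity}. A \emph{weight} is an invariant symmetric operator $D$ with $1\leq D\leq w_0$, for a given $w_0>1$. Its eigenspaces are ideals. We write $B^D=D^{1/2}BD^{1/2}$. Since $D^{-1}\geq w_0^{-1}$,
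\begin{equation}\label{weight}
h(S^D+B^D)-h(S^D)\leq h(w_0S+w_0B)-h(w_0S).
\end{equation}

Let $B\geq0$ be a bounded random operator and $a>0$, and consider
\[ F(D)=\E h(B^D)-a\log\det D,\qquad P=1-(1+B^D)^{-1}. \]
For invariant $V$, the derivative of $F$ in the direction $V^D$ is $\tr((\overline{\E P}-a)V)$. Suppose that at some weight $D$ the derivative towards every other weight is non-negative. Then the Lagrange conditions give
\begin{equation}\label{KKT}
\overline{\E P}=a+\Theta_--\Theta_+,
\end{equation}
where $\Theta_-,\Theta_+\geq0$ are supported on the \emph{bottom} eigenspace $\{D=1\}$ and the \emph{top} eigenspace $\{D=w_0\}$ respectively.

\subsection{Moves and schemes}
Let $\gamma$ be a Brownian motion with respect to some filtration under a measure $\PP$. Let $\sigma$ be a bounded stopping time, and let $\widetilde\PP$ be a probability measure with a bounded $\mathcal F_\sigma$-measurable density. We call $\gamma_\sigma$, under $\widetilde\PP$, a \emph{move}. Its \emph{time} is $\widetilde\E\sigma$, and its \emph{entropy} is $\widetilde\E\log(d\widetilde\PP/d\PP)$. Conditioning on an event of probability $p$ has entropy $\log(1/p)$.

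An \emph{elementary scheme} is a random pair $(Y,\Gamma)=(x\gamma_s,\,x\cdot\Gamma_s)$, where $x$ is a move, $\gamma$ is an independent Brownian motion, and the \emph{free time} $s\geq0$ is deterministic. Its time is $s$ plus the time of $x$, and its entropy is that of $x$. Two examples are the empty scheme $(e,0)$ and the \emph{pause} $(\gamma_t,0)$ of length $t$.

A \emph{scheme} is obtained from elementary ones by finitely many mixtures and concatenations. A mixture selects one of finitely many schemes at random, and it averages time and entropy. The concatenation of two independent schemes is $(YY',\Gamma+Y\cdot\Gamma')$, and it adds time and entropy. By the strong Markov property, the endpoint $Y$ of a scheme is a move with the same time and entropy. It is essential that \emph{the free Brownian pieces are independent of all the moves and selections}.

\subsection{Two auxiliary lemmas}

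\begin{lemma}\label{two} Let $\Phi$ be holomorphic near the closed right half-plane, with $|\Phi|\leq M$ on that half-plane. For $0<u<t$, we have $\max_{[0,u]}|\Phi|\geq M(|\Phi(t)|/M)^{2t/u}$.
\end{lemma}

\begin{proof} The map $z\mapsto\sqrt{z^2-u^2}$ sends the half-plane slit along $[0,u]$ onto the half-plane. Hence the slit has harmonic measure $\frac2\pi\arcsin\frac ut\geq\frac u{2t}$ at the point $t$. Now apply the maximum principle to $\log|\Phi|$.
\end{proof}

\begin{lemma}\label{HJ} Let $v$ be a vector in an orthogonal representation, and let $0<t\leq1$. If $|\gamma_tv-v|\leq\delta$ with probability at least $0.95$, then $|v-\overline v|\leq C\delta/\sqrt t$.
\end{lemma}

\begin{proof} The function $x\mapsto\exp(-|xv-v|^2/100\delta^2)$ is positive definite on $G$. Its mean at $\gamma_r$ therefore decreases with $r$, and it exceeds $0.94$ for $r\leq t$. Thus $\PP(|\gamma_rv-v|>10\delta)\leq1/10$ for $r\leq t$. By the strong Markov property, $|\gamma_rv-v|$ reaches $21\delta$ before time $t$ with probability at most $1/9$. The paths are continuous, so it reaches $21j\delta$ with probability at most $9^{-j}$. Hence $\E|\gamma_tv-v|^2\leq C\delta^2$. By \eqref{gap}, this mean is at least $2(1-e^{-t})|v-\overline v|^2$.
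\end{proof}

\section{From Gramians to volume}\label{gram}

For $M\geq2$, we call a scheme \emph{$M$-regular} if
\begin{equation}\label{regular}
\PP(\Gamma\geq n/M)\geq\tfrac12\qquad\text{and}\qquad\E\big\|\Gamma|_{\fr i}\big\|_2^2\leq M^2n^2\dim\fr i
\end{equation}
for every simple ideal $\fr i$. The main result of this section is the following.

\begin{prop}\label{density} The law of the endpoint of an $M$-regular scheme dominates a measure of mass $1/4$ whose density with respect to $\mu$ is at most $M^{Cn}$.
\end{prop}

\begin{proof} The simple ideals may have very different sizes with respect to $Q$, so we treat them in order of size. For a simple ideal $\fr i$, define $\Lambda_{\fr i}$ by $\|\ad Z\|_2^2=\Lambda_{\fr i}|Z|^2$, $Z\in\fr i$. The trace of $-\sum(\ad X_\alpha)^2$ on $\fr i$ is $\Lambda_{\fr i}\dim\fr i$, and hence $\Lambda_{\fr i}\geq1$. Let $\fr s_0$ be the center. For $i\geq1$, let $\fr s_i$ be the sum of the simple ideals with $2^{i-1}\leq\Lambda_{\fr i}<2^i$. Put $n_i=\dim\fr s_i$.

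Let $G_i$ be the quotient of $G$ by the connected semisimple subgroup with Lie algebra $\bigoplus_{j>i}\fr s_j$, and let $G_{-1}$ be trivial. The Lie algebra of $G_i$ is $\fr g_i=\bigoplus_{j\leq i}\fr s_j$. The kernel $F_i$ of $G_i\to G_{i-1}$ is a compact connected group with Lie algebra $\fr s_i$, and we give it the metric $Q$. Below we consider only the indices with $n_i>0$.

Set $t_0=n$ and $t_i=2^{-i}$ for $i\geq1$. Then $\diam(F_i)^2\leq Cn_it_i$. For $i\geq1$ this is Myers' theorem, since $\operatorname{Ric}\geq2^{i-3}$. For $i=0$ it follows from \eqref{cheng}: we have $A|_{\fr s_0}=1$, so $L$ induces the Laplacian of the flat torus $F_0$, whose first eigenvalue is thus at least $1$. By the Li--Yau inequality (\cite{LY86}), the heat kernel $q$ of $F_i$ satisfies
\[ q_t(x)\leq q_{2t_i}(y)\,(2t_i/t)^{n_i/2}\exp\big(\diam(F_i)^2/4t_i\big),\qquad t\leq t_i. \]
Averaging over $y$ gives $q_t\leq M^{Cn_i}$ for $t=t_iM^{-4}$.

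Let $\rho$ be a sub-probability density on $G_i$, and let $\overline\rho$ be its average over $F_i$. Put $I_i(\rho)=\sum_Z\int(Z\rho)^2/\rho$, where $Z$ runs over an orthonormal basis of $\fr s_i$ and acts as a right-invariant field. Along the heat flow of $F_i$, the quantity $\int\rho\log(\rho/\overline\rho)$ decreases at rate $I_i$, and $I_i$ is non-increasing (see \cite{BGL14}). Therefore
\begin{equation}\label{entropy}
\int\rho\log(\rho/\overline\rho)\leq t_iM^{-4}I_i(\rho)+Cn_i\log M.
\end{equation}

Next we estimate $I_i$. Given the moves and selections, $Y$ is a function of the Wiener process that drives the free pieces. Let $\mathcal D$ and $\delta$ be the corresponding Malliavin derivative and divergence, and recall that $\E\delta(u)^2\leq\E|u|^2+\E\|\mathcal Du\|_2^2$ (\cite{Nu06}, Section 1.3). Let $x_t$ be the position at free time $t$, and put $a_t^\alpha=\Ad_{x_t}X_\alpha$. The derivative of the image of $Y$ in $G_i$, in right-invariant coordinates, is the operator
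\[ b\,u=\sqrt2\,\Pi\int\sum_\alpha a_t^\alpha u_t^\alpha\,dt, \]
where $\Pi$ is the projection on $\fr g_i$. Thus $bb^*=2\Gamma|_{\fr g_i}$. Moreover, $\mathcal D_s^\alpha a_t^\beta$ equals $\sqrt2[a_s^\alpha,a_t^\beta]$ for $s<t$, and it vanishes for $s>t$. If $c_p$ and $e_p$ are the eigenvalues and eigenvectors of $\Gamma|_{\fr i}$, then $2c_pc_q\leq c_p^2+c_q^2$ gives
\begin{equation}\label{hess}
\|\mathcal Db\|_2^2=2\sum_{\fr i\subseteq\fr g_i}\sum_{p,q}c_pc_q|[e_p,e_q]|^2\leq2\sum_{\fr i\subseteq\fr g_i}\Lambda_{\fr i}\big\|\Gamma|_{\fr i}\big\|_2^2.
\end{equation}

Put $\sigma^2=n/2M$. Let $\psi_i\in[0,1]$ be a $\sigma^{-1}$-Lipschitz function of the least singular value of $b^*$, equal to $0$ below $\sigma$ and to $1$ above $2\sigma$. Let $U=b^*\max(bb^*,\sigma^2)^{-1}$. Then $\|U\|\leq\sigma^{-1}$, and $bU=1$ where $\psi_i>0$. The operator $U$ is obtained by applying the odd function $s/\max(s^2,\sigma^2)$ to the self-adjoint dilation of $b$. Lipschitz functions of self-adjoint operators are Lipschitz for $\|\cdot\|_2$ with the same constant, so $\|\mathcal DU\|_2\leq\sigma^{-2}\|\mathcal Db\|_2$. For $Z\in\fr s_i$ and smooth $f$ on $G_i$, integration by parts yields
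\[ \E[\psi_i^2\,Zf(Y)]=\E\big[f(Y)\psi_i\big(\psi_i\delta(UZ)-2\langle\mathcal D\psi_i,UZ\rangle\big)\big]. \]
Let $\rho_i$ be the density on $G_i$ of the law of $Y$ weighted by $\psi_i^2$. It exists because $\psi_i>0$ forces the free time to be positive. The last identity, the Cauchy--Schwarz inequality, \eqref{regular} and \eqref{hess} give
\[ I_i(\rho_i)\leq C\big(\sigma^{-2}n_i+\sigma^{-4}\E\|\mathcal Db\|_2^2\big)\leq C\Big(\frac{Mn_i}n+M^4\sum_{1\leq j\leq i}2^jn_j\Big). \]
We insert this in \eqref{entropy} and sum the geometric series. The result is
\[ \sum_i\int\rho_i\log(\rho_i/\overline{\rho_i})\leq Cn\log M. \]

Finally, let $\Omega=\{\Gamma\geq n/M\}$, on which all $\psi_i$ equal $1$. Let $p$ be the density of the law of $Y$ restricted to $\Omega$, and let $p_i$ be its marginal on $G_i$. The function $f_i=\log(1+p_i/p_{i-1})$ is non-negative, and $e^{f_i}$ has mean at most $2$ on each coset of $F_i$. The entropy inequality on these cosets gives
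\[ \E[1_\Omega\log^+p(Y)]\leq\sum_i\int f_i\rho_i\leq\sum_i\Big(\int\rho_i\log(\rho_i/\overline{\rho_i})+\log2\Big)\leq Cn\log M. \]
Markov's inequality completes the proof.
\end{proof}

We also need to know how far a move can carry a set.

\begin{lemma}\label{distance} Let $Y$ be a move of time $t$ and entropy at most $a\geq1$. Let $x$ be independent of $Y$ and uniform in a set $\mathcal B$ with $\mu(\mathcal B)\geq e^{-a}$. Then $d_g(\mathcal B,xY)\leq C\sqrt{ta}$ with probability at least $0.9$.
\end{lemma}

\begin{proof} Put $f=d_g(\mathcal B,\cdot)$, $T=20t$ and $F=\sup_{r\leq T}|f(x\gamma_r)-f(x)|$. Suppose first that $x$ has law $\mu$ and that $\gamma$ is not conditioned. The Lyons--Zheng decomposition (\cite{LZ88}) reads
\[ f(x\gamma_r)-f(x)=\tfrac12N_r-\tfrac12(N'_T-N'_{T-r}), \]
where $N$ and $N'$ are continuous martingales, for the forward and the backward filtration, with quadratic variation at most $2T$. Hence $\E\exp(F^2/Ct)\leq2$. The law in the statement has relative entropy at most $2a$ with respect to this one, so under it $\E F^2\leq Cta$. Now apply Markov's inequality to $F^2$ and to the stopping time.
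\end{proof}

The next three sections are devoted to the following statement.

\begin{prop}\label{schemes} For every $\ell\geq\ell_0$, there exists an $\exp(C\ell\log\ell)$-regular scheme of time at most $Cn\ell^{-1-1/200}$ and entropy at most $Cn\ell\log\ell$.
\end{prop}

\section{Increasing the determinant of the Gramian}\label{increase}

Let $\fr a$ be an ideal of dimension $m$. For a Gramian $\Gamma$ we write $B=\Gamma|_{\fr a}/m$, so that $\tr B$ is the free time. The main result of this section is the following.

\begin{prop}\label{step} Let $0<\theta\leq1/10$ and $H\geq\ell$, and put $N=\theta^{-1}\log(H\ell)$ and $k=\ell^{1/5}$. Assume that $N^{20}\leq\ell$ and $300k<\theta m$. Let $S\geq0$ be an operator on $\fr a$ with $h(e^\ell S)\leq H$ that has more than $4\theta m$ eigenvalues in $[0,e^{-\ell}]$. Then there exists an elementary scheme, of time at most $N^6/\ell$ and free time at most $1/\ell$, whose gain
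\[ \E h(e^\ell S+e^\ell B)-h(e^\ell S) \]
is strictly larger than both $k\ell/N^2$ and the entropy of the scheme.
\end{prop}

We first show that a short free piece already has many directions.

\begin{lemma}\label{short} If $1\leq k\leq\ell^{1/4}$, $300k<m$ and $\exp(-\ell^{1/4})\leq s\leq1$, then $\E h(e^\ell B_s)>k\ell$.
\end{lemma}

\begin{proof} Suppose not. Put $s_j=2^{-j}s$ and $\tau_j=\exp(-\ell/2+j\sqrt\ell)$, and let $r_j$ be the expected number of eigenvalues of $B_{s_j}$ above $\tau_j$. The sequence $r_j$ is non-increasing and $r_0\leq2k$. Hence $r_{j-1}-r_j\leq1/200$ for some $1\leq j\leq400k+1$. For this $j$ we have $t:=s_j\geq\exp(-C\ell^{1/4})$ and $\tau_j\leq e^{-\ell/4}$.

Write $B_{2t}=B_t+\gamma_t\cdot B_t'$. Let $P$ and $P'$ be the spectral projections of $B_t$ and $B_t'$ above $\tau_j$, and let $P''$ be that of $B_{2t}$ above $\tau_{j-1}$. The rank of $P''$ is at least the other two ranks, so all three agree with probability at least $0.99$. Put $\delta=e^{-\sqrt\ell/2}$. From $P\leq B_{2t}/\tau_j$ we get $\|(1-P'')P\|\leq\delta$, which for equal ranks means $\|P-P''\|\leq\delta$. The same holds for $\gamma_t\cdot P'$. Thus $\|P-\gamma_t\cdot P'\|\leq2\delta$ with probability at least $0.99$.

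Since $P'$ is independent of $(P,\gamma_t)$, there is a deterministic projection $P_0$ such that $\|P'-P_0\|\leq2\delta$ with probability at least $0.99$. Also $P$ has the same law as $P'$. Hence, with probability at least $0.96$,
\begin{equation}\label{event}
\|P-P_0\|\leq2\delta,\qquad\|\gamma_t\cdot P_0-P_0\|\leq6\delta,\qquad h(e^\ell B_t)\leq100k\ell.
\end{equation}
In particular $\tr P_0\leq200k$. Lemma \ref{HJ} now gives $\|P_0-\overline{P_0}\|_2\leq C\delta\sqrt{k/t}\leq1/10$.

An eigenvalue $b\leq\tau_j$ satisfies $b\leq\tau_j\log(1+e^\ell b)$, by concavity. On the event \eqref{event} we therefore have $\tr((1-P)B_t)\leq100k\ell\tau_j\leq t/10$, and so
\[ 0.9\,t\leq\tr(PB_t)\leq\tr(\overline{P_0}B_t)+0.2\,t\leq(200k/m+0.2)\,t. \]
This contradicts $300k<m$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
\emph{Choice of a weight.} Let $D$ minimize $h(S^D)-(1-\theta)\log\det D$ among the weights $1\leq D\leq e^\ell$ on $\fr a$, and put $R=(1+S^D)^{-1}$. Let $\fr b$ be the top eigenspace, and let $\Pi$ be the projection on the bottom one. By \eqref{KKT},
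\begin{equation}\label{Rbar}
\overline R\geq\theta(1-\Pi),\qquad\tr R\leq\theta m+\dim\fr b.
\end{equation}
More than $4\theta m$ eigenvalues of $R$ are at least $1/2$, so $\dim\fr b>\theta m$. Also $\|1-R\|_2^2\leq h(S^D)\leq H$. By \eqref{weight}, it suffices to bound $\E h(S^D+B^D)-h(S^D)$ from below.

\emph{Choice of the free time.} Put
\[ q=\lceil N^3\rceil,\quad w=\frac\ell{4q},\quad s_j=\frac{2^{-j}}\ell,\quad f_j=\E h(e^{-jw}B^D_{s_j})\qquad(0\leq j\leq q). \]
The sequence $f_j$ is non-increasing. Lemma \ref{short}, applied to $\fr b$ and $\ell/2$, gives $f_q\geq k\ell/2$. If $f_0\geq2H$, then a free piece of length $s_0$ has entropy zero and gain at least $f_0-H\geq k\ell/4$, and we are done.

Otherwise $f_0/f_q\leq H$. Then $f_{j-1}\leq(1+\eta)f_j$ for some $j$, where $\eta=2\theta/N^2$. Put $s=s_j$ and $K=e^{-(j-1)w}\gamma_s^{-1}\cdot B_s^D$, and let $B'$ be an independent copy of $e^{-(j-1)w}B_s^D$. Consider the non-negative functions of $K$
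\[ \kappa=h(e^{-w}K),\qquad\alpha=\E[h(K+B')-h(B')\mid K],\qquad\beta=h(K)-\kappa. \]
We have $\E\kappa=f_j$ and $\E(\alpha+\beta)=f_{j-1}-f_j\leq\eta f_j$. So we can fix a value of $K$ with $\alpha+\beta+\eta f_j\leq2\eta\kappa$. In particular $\kappa\geq k\ell/4$. By submodularity, for every $x\in G$,
\begin{equation}\label{capture}
\E h(S^D+x\cdot B_s^D)\geq\E h(S^D+x\cdot B')\geq h(S^D+x\cdot K)-2\eta\kappa.
\end{equation}
Thus a move that is good for the fixed operator $K$ is also good for an independent free piece.

Let $r(y)$ be the number of eigenvalues of $K$ in $[e^y,\infty)$. It vanishes for $y>\ell$. The eigenvalues below $e^w$ contribute at least as much to $\beta$ as to $\kappa$. Therefore $w\,r(w)+\int_w^\ell r(y)\,dy\geq\kappa-\beta\geq\kappa/2$. Hence there is $y\in[w,\ell]$ such that $r=r(y)$ satisfies
\begin{equation}\label{ry}
ry\geq\kappa/(4\log\ell).
\end{equation}
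Let $P$ be the corresponding spectral projection. It has rank $r$, and $K\geq e^yP$.

\emph{Choice of the move.} Let $V(x)$ be the compression of $x^{-1}\cdot R$ to the range of $P$, with eigenvalues $1\geq v_1\geq\dots\geq v_r\geq0$. Put $p=\lceil\theta r/4\rceil$ and $F(x)=e_p(V(x))$, where $e_p$ is the $p$-th elementary symmetric function of the eigenvalues. Note that $\tr(\Pi P)\leq e^{-w}\tr(\Pi K)\leq e^{-w}$. For $t=\log(4H/\theta)$, relations \eqref{gap} and \eqref{Rbar} give
\[ \E\tr V(\gamma_t)\geq\theta(r-e^{-w})-e^{-t}\sqrt{Hr}\geq\theta r/2. \]
So $\tr V(\gamma_t)\geq3\theta r/8$ with probability at least $\theta/8$, and on that event $v_p\geq\theta/8$. Hence $\E F(\gamma_t)\geq(\theta/8)^{r+1}$. On the other hand,
\[ F(x)=\sum_{i=0}^p(-1)^i\binom{r-i}{p-i}\big\langle\textstyle\bigwedge^i(1-R),\ x\cdot\bigwedge^iP\big\rangle. \]
By \eqref{gap}, the function $t\mapsto\E F(\gamma_t)$ extends to an entire function bounded by $(8H)^r$ on the right half-plane. Lemma \ref{two} provides a time $t'\leq N^6/2\ell$ with
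\[ \E F(\gamma_{t'})\geq\exp(-Cr\theta^2\ell/N^4)\geq e^{-\theta rw/100}. \]
Since $F\leq2^r$ and $\theta w$ is large, the event $F(\gamma_{t'})\geq e^{-\theta rw/50}$ has probability at least $e^{-\theta rw/50}$. Let the move $x$ be $\gamma_{t'}$ conditioned on this event. Its entropy is at most $\theta ry/50$. From $F\leq2^rv_1\cdots v_p$ we obtain
\[ h(S^D+x\cdot K)-h(S^D)\geq h(e^yV(x))\geq py-\theta rw/50-r\geq\theta ry/5. \]
By \eqref{ry}, $2\eta\kappa\leq\theta ry/10$. Hence, by \eqref{capture}, the scheme with move $x$ and free time $s$ has gain at least $\theta ry/10$. This exceeds its entropy, and it is at least $\theta k\ell/(160\log\ell)>k\ell/N^2$.
\end{proof}

The move just constructed depends on $S$, whereas the moves of a scheme may not depend on earlier free pieces. The next lemma removes this dependence. A \emph{list} is a sequence of $J$ elementary schemes, each run from the identity with fresh randomness, and each selected from a finite set as a function of the earlier outcomes. Its time and entropy are the expected sums of those of its entries. The inequalities in Proposition \ref{step} are strict, so finitely many schemes suffice for all $S$ in a compact set. We may therefore use that proposition to select the entries of a list.

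\begin{lemma}\label{list} Let $\Sigma$ be the sum of the Gramians of a list of length $J$. There is a scheme with the same time and entropy, made of $J$ pieces from the same finite set, such that for every subspace $E$ and every $a>0$,
\[ \E h(a\Gamma|_E)\geq\tfrac12\inf_{x\in G}\E h\big(a(x\cdot\Sigma)|_E\big). \]
\end{lemma}

\begin{proof} Let $(Y',\Gamma')$ be a uniformly chosen entry of the list. Its law is that of a mixture of elementary schemes. We concatenate $J$ independent copies of this mixture. Put $\varphi(S)=h(aS|_E)$, and let $I$ be the infimum in the statement. By submodularity, for all $S\geq0$ and $x\in G$,
\[ J\,\E[\varphi(S+x\cdot\Gamma')-\varphi(S)]\geq\E\varphi(S+x\cdot\Sigma)-\varphi(S)\geq I-\varphi(S). \]
After $J$ steps, the mean of $\varphi$ is thus at least $(1-(1-1/J)^J)I\geq I/2$.
\end{proof}

\section{Coarse interval of the resolution}\label{coarse}

In this section we prove Proposition \ref{schemes} for $\ell\leq n^{1/20}$. On this interval we cannot afford any loss that depends on $n$. We first construct a short scheme whose directions are evenly distributed over $\fr g$. Put $r=\ell^3/16$.

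\begin{lemma}\label{block} There exist a weight $1\leq D\leq e^{2\ell}$ on $\fr g$ and a scheme with the following properties. The scheme has time at most $\ell^{11/6}$, entropy at most $\ell^4$, and free time always at most $\ell^2$. The operator $P=1-(1+\Gamma^D/n)^{-1}$ satisfies
\[ \tfrac nr\,\overline{\E P}=1-\Theta,\qquad0\leq\Theta\leq1,\qquad\operatorname{rank}\Theta\leq n/\ell^2. \]
\end{lemma}

\begin{proof} Fix an ideal $\fr a$ of dimension $m\geq n/\ell^2$. We use Proposition \ref{step} with $\theta=1/10$ and $H=\ell^4$, so that $N=50\log\ell$. An operator $S$ with $h(e^\ell S)\leq H$ has at most $2H$ eigenvalues above $e^{-\ell}$, so the hypothesis on its eigenvalues holds automatically.

Form a list of length $J=\lceil HN^2/k\ell\rceil$ as follows. Let $S$ be the sum of the operators $B$ of the earlier entries. If $h(e^\ell S)\leq H$, take the scheme of Proposition \ref{step}, and otherwise take the empty scheme. Let $H'$ be the final mean of $h(e^\ell S)$. Either the level $H$ is passed with probability at least $1/2$, or every entry has mean gain at least $k\ell/2N^2$. In both cases $H'\geq H/2$. The list has entropy at most $H'$, time at most $JN^6/\ell\leq\ell^{11/6}$, and free time at most $J/\ell\leq\ell^2$.

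Apply Lemma \ref{list}, and mix the resulting scheme, taken with probability $H/2H'$, with the empty one. We obtain a scheme that satisfies the three stated bounds, and
\[ \E h(e^{2\ell}\Gamma|_{\fr a}/n)\geq\E h(e^\ell\Gamma|_{\fr a}/m)\geq H/4. \]

For each such scheme, consider $F(D)=\E h(\Gamma^D/n)-\frac rn\log\det D$ on the weights $1\leq D\leq e^{2\ell}$. We have $F(1)\leq\ell^2$, while $F(D)\geq H/8$ if $\fr a$ is the top eigenspace of $D$. By compactness, there are finitely many such schemes for which $\max F(D)>H/16$ whenever the top eigenspace of $D$ has dimension at least $n/\ell^2$. Let $D$ minimize $\max F$ over all weights. Its top eigenspace then has dimension less than $n/\ell^2$.

By the first order condition for a maximum of finitely many smooth functions, some mixture of these schemes satisfies \eqref{KKT} at $D$, with $a=r/n$. On the bottom eigenspace, $\overline{\E P}\leq\E\overline\Gamma/n\leq\ell^2/n<r/n$. Hence $\Theta_-=0$, and the lemma follows.
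\end{proof}

Repeating this scheme will produce all but $O(n/\ell^2)$ directions. The remaining ones are supplied by free Brownian motion.

\begin{lemma}\label{last} There exist absolute constants $\delta,C_0>0$ with the following property. Let $S\geq0$ satisfy $\tr(1+S)^{-1}\leq m$, where $m\geq n^{2/3}$, and put $T=C_0m$. If $y$ has the law of $\gamma_T$ and is independent of $\Gamma_T$, then $S+y\cdot\Gamma_T/T\geq\delta$ with probability at least $0.9$.
\end{lemma}

\begin{proof} Replace $S$ by $\min(S,n)$ and put $R=(1+S)^{-1}$, so that $\tr R\leq2m$. Write $W(y)=S+y\cdot\Gamma_T/T$. Then $0\leq W(y)\leq2n$.

\emph{A uniform starting point.} Assume first that $y$ has law $\mu$, so that $x_t=y\gamma_t$ is stationary. For $\xi\in\fr g$, each function $\langle\Ad_xX_\alpha,\xi\rangle$ is a constant plus an eigenfunction, with eigenvalue $1$, of the Killing metric on $\Ad(G)$. This metric has Ricci curvature $1/4$. By hypercontractivity (\cite{BGL14}, Chapter 5), the $L^4$ norm of such a function is at most $9$ times its $L^2$ norm. The Paley--Zygmund inequality then shows that $\langle(x\cdot A)\xi,\xi\rangle\geq|\xi|^2/2$ on a set of measure at least $2\beta$, where $\beta>0$ is a small absolute constant. Let $\mathcal U_\xi$ be the intersection of this set with
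\[ \mathcal U=\{x:\tr(R(x\cdot A))\leq2m/\beta\}. \]
By Markov's inequality, $\mu(\mathcal U_\xi)\geq\beta$.

The Poincar\'e inequality gives $-L+1_{\mathcal U_\xi}\geq\beta/3$ on $L^2(G)$. By the Feynman--Kac formula, the path spends less than $\beta T/6$ of the time interval $[0,T]$ in $\mathcal U_\xi$ with probability at most $e^{-\beta T/6}$. Thus the quadratic form $q(\xi)=\frac1T\int_0^T1_{\mathcal U}(x_t)\langle(x_t\cdot A)\xi,\xi\rangle dt$ satisfies
\begin{equation}\label{fixed}
\PP\big(q(\xi)<\beta|\xi|^2/12\big)\leq e^{-\beta T/6}\qquad\text{for each }\xi.
\end{equation}

Put $\delta=\beta/400$ and $\epsilon=\beta/30$, and let $\zeta$ be an independent Gaussian vector with covariance $R/2m$. For every path, the symmetric set $\mathcal K=\{|\zeta|\leq2,\ q(\zeta)\leq4/\beta\}$ has probability at least $1/2$. Suppose that $\langle W\xi_0,\xi_0\rangle\leq2\delta$ for some unit vector $\xi_0$. Then $\langle R^{-1}\xi_0,\xi_0\rangle\leq2$. By the Cameron--Martin formula and the symmetry of $\mathcal K$, the vector $\xi=\epsilon\zeta$ lies in $\xi_0+\epsilon\mathcal K$ with probability at least $\frac12e^{-2m/\epsilon^2}$. On that event $|\xi|\geq1/2$ and $q(\xi)\leq4\delta+8\epsilon^2/\beta<\beta|\xi|^2/12$. Fubini's theorem and \eqref{fixed} give
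\begin{equation}\label{stationary}
\PP(W\not\geq2\delta)\leq2\exp(Cm-\beta T/6).
\end{equation}

\emph{The actual starting point.} Let $\mathsf T_j$ be the Chebyshev polynomial of degree $j=\lceil\sqrt{2n/\delta}\log(100n)\rceil$, and put
\[ p(z)=\mathsf T_j\big(1+(2\delta-z)/n\big)^2\big/\,\mathsf T_j(1+\delta/n)^2. \]
Then $p\geq0$, $p\geq1$ on $[0,\delta]$, and $p\leq(50n)^{-2}$ on $[2\delta,2n]$. As a polynomial in $z/n$, its coefficients have absolute sum at most $C^j$. Expand $\tr p(W(y))$ into traces of words in $S/n$ and $y\cdot\Gamma_T/nT$. A word with $i\geq1$ letters of the second kind is a matrix coefficient $\langle v,y\cdot(\Gamma_T/nT)^{\otimes i}\rangle$ with $|v|\leq n^{i/2}$. By \eqref{gap}, changing the law of $y$ from $\mu$ to that of $\gamma_T$ changes $\E\tr p(W(y))$ by at most $e^{-T}(Cn)^j$. With \eqref{stationary}, we get
\[ \PP(W\not\geq\delta)\leq\E\tr p(W)\leq n(50n)^{-2}+2nC^je^{Cm-\beta T/6}+e^{-T}(Cn)^j. \]
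Since $j\log(2n)\leq Cm$, this is at most $0.1$ when $C_0$ is large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{schemes} for $\ell\leq n^{1/20}$]
Let $J=\lceil6n/r\rceil$. A \emph{round} consists of a pause of length $3\log n$, followed by $J$ copies of the scheme of Lemma \ref{block}, separated by pauses of length $1$. Let $\Gamma$ be the Gramian accumulated before a round, and put $R=(1+\Gamma^D/J)^{-1}$. Let $R'$ be the same operator after the round. We claim that, given the past,
\begin{equation}\label{round}
\E\tr R'\leq\tfrac12\tr R+3n/\ell^2.
\end{equation}

After a conjugation, we may assume that the round starts at $e$. Let $x_j$ be the position at which the $j$-th copy starts, and let $P_j$ be its operator $P$. Put $Z=\frac1J\sum x_j\cdot P_j$ and $U=\frac nrZ$. The round adds at least $nZ$ to $\Gamma^D/J$. For positive operators $S_1,S_2$ and any splitting $v=v_1+v_2$, we have
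\[ \langle(S_1+S_2)^{-1}v,v\rangle\leq\langle S_1^{-1}v_1,v_1\rangle+\langle S_2^{-1}v_2,v_2\rangle. \]
Taking $v_2=Uv$, which lies in the range of $Z$, we obtain
\[ \tr R'\leq\tr\big(R(1-U)^2\big)+\frac n{r^2}\tr Z. \]
The last term has mean at most $n/r\leq n/\ell^2$. By \eqref{gap}, replacing the initial pause by a Haar distributed element changes the mean of the first term by at most $1$.

After this replacement, every position is Haar distributed. The operators $V_j=\frac nrx_j\cdot P_j-(1-\Theta)$ then have mean zero, and $P_j^2\leq P_j$ gives $\E\|R^{1/2}V_j\|_2^2\leq\frac nr\tr R$. Each pause contracts the mean zero functions in $L^2(G)$ by $e^{-1}$, and each copy acts on them as a contraction. For $i<j$, conditioning on the path up to the end of the $i$-th copy therefore gives
\[ \big|\E\langle R^{1/2}V_i,R^{1/2}V_j\rangle\big|\leq e^{-(j-i)}\tfrac nr\tr R. \]
Hence $\E\tr(R(1-U)^2)\leq\tr\Theta+\frac{3n}{rJ}\tr R$, which proves \eqref{round}.

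After $\lceil2\log_2\ell\rceil$ rounds, we have $\E\tr R\leq7n/\ell^2$. Since $D/J\leq e^{3\ell}/n$, the operator $S=e^{3\ell}\Gamma/n$ satisfies $\tr(1+S)^{-1}\leq m:=70n/\ell^2$ with probability at least $0.9$. We append a pause and a free piece, each of length $T=C_0m$. By Lemma \ref{last}, the final Gramian is at least $\delta ne^{-3\ell}$ with probability at least $0.8$.

It remains to check the second condition in \eqref{regular}. Let $\fr i$ be a simple ideal of dimension $d$. The contribution of one copy to $\Gamma|_{\fr i}$ has an invariant part of Hilbert--Schmidt norm at most $\ell^2\sqrt d$, and a remainder of norm at most $\ell^2d$. By \eqref{gap}, the correlations of the remainders decay like $e^{-|i-j|}$. So a round contributes a term of mean square norm at most $\ell^4(J^2d+3Jd^2)\leq C\ell^4n^2d$. In the same way, the last free piece contributes at most $T^2d+2Td^2\leq Cn^2d$. The scheme is therefore $e^{C\ell}$-regular. Its time is at most $Cn\ell^{-7/6}\log\ell$, and its entropy is at most $Cn\ell\log\ell$.
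\end{proof}

\section{Fine interval of the resolution}\label{fine}

In this section $\ell>n^{1/20}$. Powers of $n$ are now negligible against $e^\ell$, but we can no longer afford pauses of length $1$. We take $\fr a=\fr g$, so that $B=\Gamma/n$. Put $u=\log^3\ell/\ell$ if $\ell\leq n^4$, and $u=\ell^{-2}$ if $\ell>n^4$. We first show how to gain one prescribed direction.

\begin{lemma}\label{single} For every unit vector $\xi\in\fr g$, there is an elementary scheme of time at most $2u$ and entropy at most $\ell$ such that $\PP(\langle B\xi,\xi\rangle\geq e^{-\ell})\geq1/2$. Finitely many schemes suffice for all $\xi$.
\end{lemma}

\begin{proof} Put $f(t)=\E\langle(\gamma_t\cdot A)\xi,\xi\rangle$, $I(t)=\int_0^tf$ and $t_0=\log2n$. By \eqref{gap}, $|f|\leq n$ on the right half-plane, and $f\geq1/2$ on $[t_0,\infty)$. We claim that $I(u)\geq e^{-\ell/4}$.

If $\ell\leq n^4$, apply Lemma \ref{two} to $I(z)/(z+t_0)$. This function is bounded by $n$, and it is at least $1/6$ at $2t_0$. We get $2I(u)\geq(6n)^{-4t_0/u}$, which suffices.

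If $\ell>n^4$, we use an argument of Tur\'an type. Put $d=n^2$ and $v=u/d$. The numbers $c_j=\int_{jv}^{(j+1)v}f\geq0$ satisfy a linear recurrence of order $d$ whose characteristic roots lie in $[0,1]$. By Newton's interpolation formula, the remainder of $z^j$ modulo the characteristic polynomial has coefficients of absolute sum at most $\sum_{i<d}\binom ji2^i\leq(2j)^d$. For $j=\lceil t_0/v\rceil$, this gives $v/2\leq c_j\leq(2j)^dI(u)$. Hence $I(u)\geq\exp(-C\sqrt\ell\log\ell)$, and the claim follows.

The continuous process $N_t=\langle B_t\xi,\xi\rangle$ satisfies $N_u\leq1$, so the claim gives $\PP(N_u\geq e^{-\ell/2})\geq2e^{-\ell/2}$. Consider the closed set
\[ \mathcal U=\big\{x:\PP\big(\langle(x\cdot B_u)\xi,\xi\rangle\geq2e^{-\ell}\big)\geq1/2\big\}. \]
Apply the strong Markov property at the times when $N_t$ reaches a multiple of $2e^{-\ell}$. The probability that $N_u\geq2je^{-\ell}$ while $\gamma$ avoids $\mathcal U$ on $[0,u]$ is then at most $2^{-j}$. Taking $j=\lfloor e^{\ell/2}/2\rfloor$, we see that $\gamma$ hits $\mathcal U$ by time $u$ with probability at least $e^{-\ell/2}$. As the move, take $\gamma$ conditioned on this event and stopped at the hitting time. As the free time, take $u$. Since $\|B\|\leq1$, this scheme also works for all unit vectors within $e^{-\ell}/2$ of $\xi$.
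\end{proof}

We will use the following observation. Let $S,S'\geq0$ with $\|S'\|\leq e^\ell$, and let $0<a,b\leq1$. Suppose that $E$ is a spectral subspace of $S$ with $S\geq a$ on $E^\perp$, and that $S'|_{E'}\geq b$ for a subspace $E'\subseteq E$. Then
\begin{equation}\label{combine}
(S+S')|_{E^\perp\oplus E'}\geq abe^{-\ell}/5.
\end{equation}
Indeed, let $q$ be the value of the form $S+S'$ at $v+v'\in E^\perp\oplus E'$. Then $a|v|^2\leq q$ and $\sqrt b\,|v'|\leq\sqrt q+e^{\ell/2}|v|$.

\begin{proof}[Proof of Proposition \ref{schemes} for $\ell>n^{1/20}$]
We construct a list of length $O(n)$ in two parts. Every sum of operators $B$ that occurs has trace at most $e^{\ell/2}$.

If $\ell>n^4$, the first part is empty, and we put $\theta=1$ and $S=0$. If $\ell\leq n^4$, put $\theta=\ell^{-1/100}$ and $H=2n\ell$. Then $N\leq\ell^{1/50}$ and $300k<\theta n$, and the current sum $S$ always satisfies $h(e^\ell S)\leq H$. We apply Proposition \ref{step} as long as $S$ has more than $4\theta n$ eigenvalues in $[0,e^{-\ell}]$, and use the empty scheme afterwards. The total gain is at most $H$, so the expected number of non-empty entries is at most $2nN^2/k$. Hence, after $\lceil8nN^2/k\rceil$ entries, the spectral subspace $E$ of $S$ for $[0,e^{-\ell}]$ has dimension at most $4\theta n$ with probability at least $3/4$. This part has entropy at most $H$ and time at most $CnN^8/k\ell\leq Cn\ell^{-1-1/25}$.

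The second part has $\lceil200\theta n\rceil$ entries, which are all empty if $\dim E>4\theta n$. Let $S'$ be its current sum. As long as $S'|_E$ has an eigenvalue below $e^{-2\ell}$, we apply Lemma \ref{single} to a corresponding eigenvector. Each such entry increases the mean of $h(e^{2\ell}S'|_E)$ by at least $\ell/4$, and this quantity never exceeds $3\ell\dim E$. The expected number of non-empty entries is thus at most $48\theta n$. So, given $\dim E\leq4\theta n$, we end with $S'|_E\geq e^{-2\ell}$ with probability at least $3/4$.

By \eqref{combine}, $S+S'\geq e^{-5\ell}$ with probability at least $1/2$. The whole list has entropy at most $Cn\ell$ and time at most $Cn\ell^{-1-1/100}\log^3\ell$. Lemma \ref{list} gives a scheme with the same time and entropy such that
\[ \E h(e^{6\ell}B|_E)\geq\tfrac14\ell\dim E\qquad\text{for every subspace }E. \]
If $m'$ is the number of eigenvalues of $B|_E$ in $[e^{-6\ell},\infty)$, then $h(e^{6\ell}B|_E)\leq7\ell m'+\dim E$. Thus $\E m'\geq\dim E/30$.

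Now concatenate $i$ copies of this scheme. By \eqref{combine} and induction, the expected number of eigenvalues of $\Gamma/n$ below $e^{-8i\ell}$ is at most $n(29/30)^i$. For $i=\lceil30\log2n\rceil\leq C\log\ell$, there are no such eigenvalues with probability at least $1/2$. The second condition in \eqref{regular} holds because $\|\Gamma\|_2\leq ne^\ell$. The time and entropy satisfy the required bounds.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{volume}}\label{proofs}

\begin{proof}[Proof of Theorem \ref{volume}]
Put $a(\ell)=C_1n\ell\log\ell$, where $C_1$ is a large absolute constant. Suppose that a ball $\mathcal B$ has measure at least $e^{-a(2\ell)}$. Let $x$ be uniform in $\mathcal B$, and let $Y$ be the endpoint of an independent scheme given by Proposition \ref{schemes}. By Lemma \ref{distance}, with probability at least $0.9$ the point $xY$ lies within distance
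\[ C\sqrt{n\ell^{-1-1/200}a(2\ell)}\leq Cn\ell^{-1/500} \]
of $\mathcal B$. By Proposition \ref{density}, the law of $xY$ dominates a measure of mass $1/4$ and density at most $\exp(Cn\ell\log\ell)$, where this last constant does not depend on $C_1$. Hence the ball enlarged by $Cn\ell^{-1/500}$ has measure at least $0.15\exp(-Cn\ell\log\ell)\geq e^{-a(\ell)}$.

Fix $\ell\geq\ell_0$. The ball $B_g(n\ell^{-1/500})$ has positive measure, and so its measure is at least $e^{-a(2^j\ell)}$ for some $j$. We apply the previous step at the resolutions $2^{j-1}\ell,\dots,2\ell,\ell$. The added radii form a geometric series, and therefore
\[ \mu\big(B_g(Cn\ell^{-1/500})\big)\geq e^{-a(\ell)}. \]
The choice $\ell=\max\{\ell_0,(C/\varepsilon)^{500}\}$ gives the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{volume}, every ball of radius $n$ has measure at least $e^{-Cn}$. Since $\lambda_1=1$, the Gromov--Milman theorem (\cite{GM83}) states that a $1$-Lipschitz function differs from its median by more than $r$ only on a set of measure at most $Ce^{-cr}$. Apply this to $f=d_g(e,\cdot)$. Every ball of radius $n$ contains a point where $f$ is within $Cn$ of its median. Thus $f$ is everywhere within $Cn$ of its median, and $\diam(G,g)\leq Cn$.

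For the optimality, the Minkowski--Hlawka theorem provides a lattice $\Lambda\subset\mathbb R^n$ of covolume one whose dual has no non-zero vector shorter than $c\sqrt n$. The torus $\mathbb R^n/\Lambda$ has $\lambda_1\geq cn$. Since it has volume one, its diameter is at least $c\sqrt n$.
\end{proof}

\section{Applications of Theorem \ref{main}}\label{apps}

\begin{proof}[Proof of Corollary \ref{homog}]
By Theorem 1.3 in \cite{La20b}, an upper bound for $\lambda_1\diam^2$ over all left-invariant metrics on $G$ also holds for all $G$-invariant metrics on $G/K$, whenever $K$ is closed and connected. The result follows from Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{control}]
Fix a basis $E_1,\dots,E_n$ of $\fr g$. For $\epsilon>0$, the operator $\sum Z_i^2+\epsilon^2\sum E_j^2$ is the Laplacian of a left-invariant Riemannian metric with $\lambda_1\geq\lambda$. By Theorem \ref{main}, any given element is reached at time $1$ by a solution of
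\[ \dot x=\sum u_i^\epsilon Z_i(x)+\epsilon\sum v_j^\epsilon E_j(x),\qquad|u^\epsilon|^2+|v^\epsilon|^2\leq Cn^2/\lambda. \]
Let $\epsilon\to0$ along a sequence for which the controls $u^\epsilon$ converge weakly and the curves converge uniformly. The limit is the required solution.
\end{proof}

\end{document}
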